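\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kF}{k_{\mathrm F}}
\newcommand{\BF}{B_{\mathrm F}}
\newcommand{\nR}{n^{\mathrm{RPA}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\di}{\,\mathrm{d}}

\title{Momentum Distribution in the Ground State\\ of a Fermi Gas with Coulomb Interaction}
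\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the momentum distribution in the exact ground states of a three-dimensional mean-field Fermi gas, for a class of potentials that contains the Coulomb potential. At every momentum $q$ it agrees with the random phase approximation up to an error $O(\kF^{-2+\delta}e(q)^{-1})$, where $e(q)$ is the energy distance from the Fermi surface. In particular, it jumps by $1-O(\kF^{-2+\delta})$ across that surface. Such formulas were previously available only for trial states, and for the Coulomb potential only with error $O(\kF^{-3/2+\delta}e(q)^{-1})$. The proof applies a pull-through formula to a grand-canonical minimizer, closes the resulting estimates by a bootstrap, and identifies the particle number at the end.
\end{abstract}

\section{Introduction and Main Result}

Let $N$ spinless fermions move on the torus $\mathbb T^3=\mathbb R^3/2\pi\Z^3$, with Hamiltonian
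\begin{equation}\label{eq:H}
H_N=-\sum_{j=1}^N\Delta_{x_j}+\kF^{-1}\sum_{i<j}V(x_i-x_j),\qquad V(x)=\frac1{(2\pi)^3}\sum_{k\in\Z^3}\hat V(k)e^{ik\cdot x},
\end{equation}
acting on antisymmetric wave functions. We set $\hat V(0)=0$, as this mode only adds a constant. The particle number is $N=|\BF|$, where $\BF=\{p\in\Z^3:|p|\le\kF\}$ is the Fermi ball, and $\kF\to\infty$ is the mean-field limit. Our subject is the momentum distribution
\[
n(q)=\ev{\Psi,a_q^*a_q\Psi},\qquad q\in\Z^3,
\]
of a ground state $\Psi$, where $a_q$ annihilates the plane wave of momentum $q$. For $V=0$ it is the indicator function $\one_{\BF}$. Daniel and Vosko \cite{DV60} used the random phase approximation (RPA) to predict the leading correction for the electron gas. We prove the mean-field version of their formula.

\paragraph{The Ground State Problem in Context}
The RPA for the ground state energy goes back to \cite{GB57,Saw57}. In the mean-field limit it was justified to second order in \cite{HPR20}, by collective bosonization in \cite{BNPSS20,BNPSS21,BPSS23}, and by bosonization of individual particle--hole pairs in \cite{CHN23a}. The Coulomb potential was treated in \cite{CHN23b,CHN24}. Recent extensions concern two dimensions \cite{CL26} and an upper bound in the thermodynamic limit \cite{BLPS26}.

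These results do not determine $n(q)$. Moving one particle across the Fermi surface can cost an energy of order one, whereas the error in \cite{CHN24} is $O(\kF^{5/6+\delta})$. The momentum distribution has therefore been studied in trial states, first by Benedikter and Lill \cite{BL25}. For the trial state of \cite{CHN23b}, Benedikter, Lill and Naidu \cite{BLN25} obtained the RPA formula with error $O(\kF^{-7/6+\delta}e(q)^{-1})$ for Coulomb-type potentials, and $O(\kF^{-2+\delta}e(q)^{-1})$ for summable $\hat V$. They conjectured that the formula also describes the ground state. Independently, Ou Yang \cite{OY25} treated the same trial state for all nonnegative even $\hat V\in\ell^2$, with an explicit exchange term and error $O(\kF^{-3/2+\delta}e(q)^{-1})$. For a trial state of the dilute gas, see \cite{BGLL26}. We are not aware of an earlier pointwise result for the ground state of \eqref{eq:H}.

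\subsection{Main Result}

Put $\mu_0=\min_{p\notin\BF}|p|^2-\frac12=\kF^2+O(1)$ and
\[
e(q)=\big||q|^2-\mu_0\big|\ge\tfrac12,\qquad L_k=(\BF+k)\setminus\BF,\qquad g_k=\frac{\hat V(k)}{2(2\pi)^3\kF}.
\]
For $p\in L_k$ let $\lambda_{k,p}=\frac12(|p|^2-|p-k|^2)=\frac12(e(p)+e(p-k))$. With
\[
I_k(\lambda)=\frac1\pi\int_0^\infty\frac{g_k(t^2-\lambda^2)(t^2+\lambda^2)^{-2}}{1+2g_k\sum_{p\in L_k}\lambda_{k,p}(t^2+\lambda_{k,p}^2)^{-1}}\di t,
\]
the RPA correction, in the form given in \cite{BLN25}, is
\begin{equation}\label{eq:nRPA}
\nR(q)=\sum_{k:\,q\in L_k}I_k(\lambda_{k,q})\quad(q\notin\BF),\qquad
\nR(q)=\sum_{k:\,q+k\in L_k}I_k(\lambda_{k,q+k})\quad(q\in\BF).
\end{equation}

\begin{theorem}[Main result]\label{thm:main}
Assume that
\begin{equation}\label{eq:hyp}
\hat V\text{ is radial and nonincreasing on }\Z^3\setminus\{0\},\qquad 0\le\hat V(k)\le C|k|^{-2}.
\end{equation}
For every $\delta>0$ there is $C_\delta$ such that, for $\kF\ge C_\delta$, every normalized ground state of $H_N$ satisfies, for all $q\in\Z^3$,
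\begin{equation}\label{eq:main}
n(q)=\begin{cases}\nR(q)+\cE(q),&q\notin\BF,\\ 1-\nR(q)+\cE(q),&q\in\BF,\end{cases}
\qquad|\cE(q)|\le\frac{C_\delta\kF^{\delta}}{e(q)\,(\kF^2+e(q))},
\end{equation}
and
\begin{equation}\label{eq:size}
|n(q)-\one_{\BF}(q)|\le C_\delta\kF^\delta\,(\kF+e(q))^{-2}.
\end{equation}
If also $\hat V(k)\ge c|k|^{-2}$ for some $c>0$ and all $k\ne0$, as for the Coulomb potential, then for every $\theta>0$
\begin{equation}\label{eq:ratio}
\frac{|n(q)-\one_{\BF}(q)|}{\nR(q)}\longrightarrow1\qquad\text{uniformly in }\ \kF^\theta\le e(q)\le\kF^{2-\theta}.
\end{equation}
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item Hypothesis \eqref{eq:hyp} is that of \cite[Theorem~1.1]{BLN25}. In that theorem one may thus take the ground state itself as the trial state, and the stronger error bound stated there for summable $\hat V$ holds for the whole class. The trial state result of \cite{OY25} covers more potentials than ours.
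\item By \eqref{eq:size}, the jump at the Fermi surface has height $1-O(\kF^{-2+\delta})$, and the expected number of particles outside $\BF$ is $O(\kF^\delta)$.
\item For $e(q)$ of order one, our error bound is not smaller than $\nR(q)$, so we obtain only the upper bound \eqref{eq:size} there. We do not prove uniqueness of the ground state. The gap $e(q)\ge\frac12$ is essential, and nothing is claimed about the thermodynamic limit.
\end{enumerate}
\end{remarks}

The proof compares sectors with different particle numbers. Let $H_{N'}$ be the operator \eqref{eq:H} for $N'$ particles, with $\kF$ unchanged, and let $E_{N'}$ be its lowest eigenvalue.

\begin{proposition}[Grand-canonical minimizers]\label{prop:main}
Assume \eqref{eq:hyp}. There is a chemical potential $\mu=\mu(\kF)$ with the following property. If $N_*$ minimizes $E_{N'}-\mu N'$ over $0\le N'\le2N$, then \eqref{eq:main} and \eqref{eq:size} hold for every normalized ground state of $H_{N_*}$, for $\kF\ge C_\delta$.
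\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:nRPA}, the sums of $\nR$ over $\BF$ and over its complement both equal $\sum_k\sum_{p\in L_k}I_k(\lambda_{k,p})$. This series has nonnegative terms and converges, by Lemmas~\ref{lem:matrices} and~\ref{lem:size}. Summing \eqref{eq:main} over $q$ and using \eqref{eq:shellsum} therefore gives
\[
|N_*-N|\le\sum_q|\cE(q)|\le C_\delta\kF^{-1+2\delta}.
\]
As $N_*-N$ is an integer, $N_*=N$ for large $\kF$. So Proposition~\ref{prop:main} applies to every ground state of $H_N$. Finally, \eqref{eq:ratio} follows from \eqref{eq:main} and the lower bound in Lemma~\ref{lem:size}.
\end{proof}

It remains to prove Proposition~\ref{prop:main}. Section~\ref{sec:setting} derives the pull-through formula, a device familiar from quantum field theory \cite{Fro73}. Sections~\ref{sec:prelim} and~\ref{sec:apriori} contain preliminary and a priori bounds. In Section~\ref{sec:modes} we solve the linearized equation of motion for particle--hole pairs, following Sawada \cite{Saw57} and using the matrices of \cite{CHN23a}. In Section~\ref{sec:errors} we add a cubic correction to the annihilation operator and estimate the errors; similar corrected operators occur in the factorization of the Hamiltonian in \cite{CHN24}. Section~\ref{sec:leading} evaluates the leading term. Section~\ref{sec:conclusion} closes the estimates by a bootstrap on the largest occupation number, an idea introduced for trial states in \cite{BL25}.

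\section{Grand-Canonical Setting}\label{sec:setting}

From now on $\kappa=\kF$. We write $X\prec Y$ if for each $\epsilon>0$ there is $C_\epsilon$ such that $X\le C_\epsilon\kappa^\epsilon Y$ for $\kappa\ge C_\epsilon$, uniformly in all momenta, coefficients and vectors involved. We often use
\begin{equation}\label{eq:g}
\sum_kg_k^2\le C\kappa^{-2},\qquad\sum_{k\in S}g_k\le C\kappa^{-1}|S|^{1/3}\quad(S\subset\Z^3).
\end{equation}

We work on fermionic Fock space. Put $s_p=1$ and $c_p=a_p$ for $p\notin\BF$, and $s_p=-1$ and $c_p=a_p^*$ for $p\in\BF$. The $c_p$ satisfy the canonical anticommutation relations (CAR). Colons denote normal ordering with respect to the $c_p$, and $c^\#$ stands for $c$ or $c^*$. Call $p$ \emph{low} if $e(p)\le\kappa$ and \emph{high} otherwise. With $w_p=\min\{1,e(p)/\kappa\}$, set
\[
\cN=\sum_pc_p^*c_p,\qquad\cT=\sum_pe(p)c_p^*c_p,\qquad\cM=1+\sum_pw_pc_p^*c_p .
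\]
Then $\cN\le2\cT$ and $\cN\le2\kappa\cM\le2(\cT+\kappa)$.

All coefficient functions below are real. Let $X_k(f)=\sum_pf_p\no{a_{p-k}^*a_p}$ and, for $k\neq0$, $\rho_k=X_k(1)$. For $f\in\ell^2(L_k)$ put
\[
b_k(f)=\sum_{p\in L_k}f_pc_{p-k}c_p,\qquad b_k^\dagger(f)=b_{-k}(f(-\,\cdot))^* .
\]
Then $\rho_k=b_k(1)+b_k^\dagger(1)+D_k$, where $D_k$ collects the terms with $s_p=s_{p-k}$. By Wick's theorem, the second quantized Hamiltonian is
\[
E_{\rm FS}+\sum_p\big(|p|^2-\Sigma(p)\big)\no{a_p^*a_p}+W,\qquad W=\sum_kg_k\no{\rho_k^*\rho_k},\quad\Sigma(p)=2\sum_kg_k\one_{\BF}(p-k),
\]
where $E_{\rm FS}$ is the energy of the filled Fermi ball. Fix $p_0$ with $e(p_0)=\frac12$. The next lemma is the only place where monotonicity of $\hat V$, or more symmetry than evenness, is used.

\begin{lemma}[Exchange energy]\label{lem:exchange}
For large $\kappa$ and all $p$ we have $|\Sigma(p)-\Sigma(p_0)|\le\min\{C,e(p)/2\}$.
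\end{lemma}

\begin{proof}
By \eqref{eq:g}, $0\le\Sigma\le C$. So we only need to consider $e(p)\le2C$, in which case $||p|-|p_0||\le1$. For $k\ne0$ write $\hat V(k)=\int\one(|k|\le r)\di\nu(r)$, with a positive measure $\nu$ on $[1,\infty)$ such that $\nu([r,\infty))\le Cr^{-2}$. The number of lattice points in the convex set $\{|k|\le r,\ |k-p|\le\kappa\}$ is its volume plus $O(\min\{r,\kappa\}^2)$. The volume depends on $p$ only through $|p|$, and changes by $O(\min\{r,\kappa\}^2)$ when $p$ is replaced by $p_0$. Hence
\[
|\Sigma(p)-\Sigma(p_0)|\le C\kappa^{-1}\int\min\{r,\kappa\}^2\di\nu(r)\le C\kappa^{-1}\log\kappa\le\tfrac14 .\qedhere
\]
\end{proof}

We choose $\mu=\mu_0-\Sigma(p_0)$ and let $N_*$ and $\Psi$ be as in Proposition~\ref{prop:main}. Let $K$ act on the $N'$-particle sector as $H_{N'}-\mu N'-(E_{N_*}-\mu N_*)$. Then $K\Psi=0$, and $K\ge0$ on the space $\mathcal F_{\le2N}$ of at most $2N$ particles. Moreover,
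\begin{equation}\label{eq:K}
K=\sum_p\varepsilon_pc_p^*c_p+W+E_*,\qquad|\varepsilon_p-e(p)|\le\min\{C,e(p)/2\},
\end{equation}
where the constant $E_*$ is nonnegative, being the expectation of $K$ in the filled Fermi ball. Since $V\in L^2$, the domain of $K$ in each sector is the Sobolev space $H^2$. The $c_p^\#$ preserve this regularity, which justifies the commutator identities below.

For $q\in\Z^3$ write $q_k=q-s_qk$. Split the nonzero $k$ according to whether $q_k$ lies on the opposite or the same side of the Fermi surface as $q$:
\[
\cO_q=\{k:s_{q_k}=-s_q\},\qquad\cS_q=\{k\ne0:s_{q_k}=s_q\}.
\]
With $\lambda_k(q)=\frac12(e(q)+e(q_k))$, both cases of \eqref{eq:nRPA} read $\nR(q)=\sum_{k\in\cO_q}I_k(\lambda_k(q))$. Put $j_q=[a_q,W]=2\sum_kg_k\no{a_{q-k}\rho_k}$. Then $J_q=[c_q,W]$ equals $j_q$ for $q\notin\BF$ and $-j_q^*$ for $q\in\BF$, so
\begin{equation}\label{eq:J}
[c_q,K]=\varepsilon_qc_q+J_q,\qquad J_q=2s_q\sum_{k\in\cO_q}g_kc_{q_k}^*\rho_k+2s_q\sum_{k\in\cS_q}g_k\rho_kc_{q_k}.
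\end{equation}
Applying this to $\Psi$ gives the \emph{pull-through formula}
\begin{equation}\label{eq:pull}
(K+\varepsilon_q)c_q\Psi=-J_q\Psi .
\end{equation}
The quantity to be computed is $\|c_q\Psi\|^2=|n(q)-\one_{\BF}(q)|$.

\section{Preliminary Bounds}\label{sec:prelim}

\subsection{Lattice Sums}

Estimates of the following kind are standard in this subject; compare \cite{BPSS23,CHN23a,CHN24}.

\begin{lemma}\label{lem:lattice}
Let $k\ne0$ and $1\le E,E'\le\kappa^{100}$.
\begin{enumerate}
\item[(a)] $\#\{p:e(p)\le E\}\prec(\kappa+\sqrt E)E$ and $\#\{p:e(p)\le E,\ e(p-k)\le E'\}\prec EE'$.
\item[(b)] $|L_k|$ is comparable to $\kappa^2\min\{|k|,\kappa\}$. Also $\sum_{p\in L_k}\lambda_{k,p}^{-1}\prec\kappa$ and $\sum_{p\in L_k}\lambda_{k,p}^{-2}\prec1$.
\item[(c)] The sum of $(w_pw_{p-k})^{-1}$ over those $p$ for which $p$ or $p-k$ is low is $\prec\kappa^2$.
\item[(d)] $\sum_\ell g_\ell(\kappa+e(q-\ell))^{-1}\prec\kappa^{-2}$. In particular, $\sum_{\ell:\,q-\ell\text{ low}}g_\ell\prec\kappa^{-1}$.
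\end{enumerate}
\end{lemma}

\begin{proof}
(a) Prescribing $m=|p|^2$ and $|p-k|^2$ prescribes $t=p\cdot k$. Choose $v\in\Z^3$ with $v\perp k$ and $0<|v|\le|k|$. The integers $x=p\cdot(k\times v)$ and $y=p\cdot v$ then determine $p$, and
\[
x^2+|k|^2y^2=|v|^2(|k|^2m-t^2)=:m'.
\]
If $m'>0$, each solution generates an ideal of norm $m'$ in $\mathbb Z[i]$. So there are at most $4d(m')\prec1$ solutions, where $d$ is the divisor function. If $m'=0$ there is one. This gives the second bound. Taking $k=(0,0,1)$ and summing over $t$ gives $\prec1+\sqrt m$ lattice points on $|p|^2=m$, hence the first bound. Dyadic summation yields
\begin{equation}\label{eq:shellsum}
\sum_{e(p)\le C\kappa^2}e(p)^{-1}\prec\kappa,\qquad\sum_{p\text{ low}}w_p^{-1}\prec\kappa^2,\qquad\sum_{p\text{ low}}w_p^{-2}\prec\kappa^3 .
\end{equation}

(b) The upper bound follows from $L_k\subset\{\kappa<|p|\le\kappa+|k|\}$ and $|L_k|\le N$. Each progression $p+\Z k$ that meets $\BF$ has at most $1+2\kappa/|k|$ points in $\BF$ and one point in $L_k$, which gives the lower bound. The first sum is bounded by \eqref{eq:shellsum}, since $\lambda_{k,p}\ge e(p-k)/2$. In the second, each dyadic range $\lambda_{k,p}\sim E\le\kappa^2$ contributes $\prec1$ by (a), and the rest contributes at most $N\kappa^{-4}$.

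(c) If only one of the two points is low, use \eqref{eq:shellsum}. If both are low, the dyadic range $e(p)\sim E$, $e(p-k)\sim E'$ contributes $\prec EE'\cdot\kappa^2/(EE')$.

(d) For $\kappa\le E\le\kappa^2$, the set $\{e\le E\}$ lies within distance $CE/\kappa$ of the Fermi sphere. By comparing volumes, it has at most $C\min\{r,\kappa\}^2E/\kappa$ points in any ball of radius $r\ge1$. Hence $\sum_{\ell\ne0,\,e(q-\ell)\le E}|\ell|^{-2}\le C(E/\kappa)\log\kappa$. For $E\ge\kappa^2$ the same sum is at most $C\sqrt E$. Now divide by $E$ and sum over dyadic $E\ge\kappa$.
\end{proof}

Let $\Gamma_k$ be the set of $p$ such that $s_p\ne s_{p-k}$, or $p$ is low, or $p-k$ is low. By (b) and (c),
\begin{equation}\label{eq:Gamma}
\sum_{p\in\Gamma_k}\frac1{w_pw_{p-k}}\prec\kappa^2\min\{|k|,\kappa\},\qquad\sum_kg_k^2\sum_{p\in\Gamma_k}\frac1{w_pw_{p-k}}\prec1 .
\end{equation}

\subsection{Operator Estimates}

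Let $Y$ be a sum of products of a bounded number of operators $c_p^\#$. We write
\[
Y=\OO(\alpha)\ \text{ if }\ \|Y\psi\|\prec\alpha\|\cM^m\psi\|,\qquad
Y=\OO_{\cN}(\alpha)\ \text{ if }\ \|Y\psi\|\prec\alpha\|\cM^m(\cN+1)^{1/2}\psi\|,
\]
for some fixed $m$ and all $\psi$. Such a $Y$ changes $\cM$ and $\cN$ by bounded amounts. Decomposing into joint spectral subspaces of unit width therefore shows that, in these estimates, powers of $\cM$ and $\cN+1$ can be moved through $Y$ at the cost of a constant. Thus both classes are closed under adjoints, $\OO(\alpha)\OO(\beta)=\OO(\alpha\beta)$, and $\OO_\cN(\alpha)$ implies $\OO(\kappa^{1/2}\alpha)$.

\begin{lemma}\label{lem:CS}
Let $r\in\{1,2\}$, $\mathbf x=(x_1,\dots,x_r)$ and $w_{\mathbf x}=w_{x_1}\cdots w_{x_r}$.
\begin{enumerate}
\item[(a)] $\|\sum_{\mathbf x}c_{x_1}^*\cdots c_{x_r}^*\zeta_{\mathbf x}\|^2\le C\sum_{\mathbf x}w_{\mathbf x}^{-1}\|\cM^{r/2}\zeta_{\mathbf x}\|^2$ for all vectors $\zeta_{\mathbf x}$.
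\item[(b)] If $Z_{\mathbf x}=\OO(\alpha_{\mathbf x})$ uniformly and $0\le i\le r$, then
\[
\sum_{\mathbf x}c_{x_1}^*\cdots c_{x_i}^*Z_{\mathbf x}c_{x_{i+1}}\cdots c_{x_r}=\OO\Big(\big(\textstyle\sum_{\mathbf x}\alpha_{\mathbf x}^2/w_{\mathbf x}\big)^{1/2}\Big).
\]
For $r=1$ this operator is also $\OO_\cN((\sum_x\alpha_x^2)^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real $t$ we have $\sum_xw_x\|\cM^tc_x\psi\|^2\le C_t\|\cM^{t+1/2}\psi\|^2$ and $\sum_x\|\cM^tc_x\psi\|^2\le C_t\|\cM^t\cN^{1/2}\psi\|^2$. Take the scalar product with a test vector, move the creation operators onto it, and apply the Cauchy--Schwarz inequality and these two bounds.
\end{proof}

\begin{lemma}\label{lem:ops}
Let $k\ne0$.
\begin{enumerate}
\item[(a)] $X_k(f)=\OO_\cN(\|f\|_2)$ and $\rho_k=\OO(\kappa|k|^{1/2})$. Moreover,
\[
\|D_k\psi\|\le\|\cN\psi\|,\qquad\|b_k(f)\psi\|\prec\kappa^{1/2}\|f\|_\infty\|\cT^{1/2}\psi\|.
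\]
\item[(b)] $\sum_\ell g_\ell m_\ell\no{a_{p-\ell}\rho_\ell}=\OO(\|m\|_\infty)$. In particular, $J_p=\OO(1)$.
\item[(c)] The commutators of $J_p$ or $J_p^*$ with $b_k(f)$ or $b_k^\dagger(f)$ are $\OO(\kappa\|f\|_\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is Lemma~\ref{lem:CS}(b) with $r=1$. The operator $D_k$ is the second quantization, with respect to the $c_p$, of a contraction, so it is dominated by $\cN$. Likewise its part $D_k'$ with both momenta high satisfies $\|D_k'\psi\|\le\|\cM\psi\|$. The difference $\rho_k-D_k'$ is a sum over $\Gamma_k$, and we use Lemma~\ref{lem:CS}(b) with $r=2$ and \eqref{eq:Gamma}. Finally, $\|b_k(f)\psi\|\le\|f\|_\infty\sum_{x\in\BF}\|c_x\psi\|$; now use Cauchy--Schwarz and \eqref{eq:shellsum}.

(b) For $\rho_\ell-D_\ell'$ use Lemma~\ref{lem:CS}(b) with $\mathbf x$ the two momenta of $\rho_\ell$, which determine $\ell$, and $Z_{\mathbf x}=\pm g_\ell m_\ell a_{p-\ell}$. Then apply \eqref{eq:Gamma}. For $D_\ell'$ use the lemma with $r=1$, $x=p-\ell$ and $Z_x=g_\ell m_\ell D_\ell'$, noting that $\sum_\ell g_\ell^2/w_{p-\ell}\le C\kappa^{-1}$.

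(c) Up to signs, adjoints and $k\to-k$, we must bound $[j_p,X_k(f)]$ for $f$ supported on at most $|L_k|$ points. Wick's theorem gives
\[
[j_p,X_k(f)]=2\sum_\ell g_\ell f_{p+k-\ell}\no{a_{p+k-\ell}\rho_\ell}+2\sum_\ell g_\ell\no{a_{p-\ell}X_{k+\ell}(f-f(\cdot-\ell))}+\vartheta a_{p+k}.
\]
The double contractions satisfy $|\vartheta|\le C(g_k\|f\|_1+\sum_\ell g_\ell|f_{p+k-\ell}|)\le C\kappa\|f\|_\infty$. The first sum is $\OO(\|f\|_\infty)$ by (b). For the second, use Lemma~\ref{lem:CS}(b) with $\mathbf x$ the two momenta of $X_{k+\ell}$. On any set of at most $2N$ points $y$ we have $\sum_y(w_yw_{y-k-\ell})^{-1}\prec\kappa^3$, by Cauchy--Schwarz and \eqref{eq:shellsum}. So the second sum is $\OO(\kappa^{1/2}\|f\|_\infty)$.
\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

In the $N$-particle sector, a kinetic energy bound of the type we need is contained in \cite[Theorem~1.1]{CHN24}. We need it in the other sectors too, together with a two-sided bound on $W$, so we give a direct proof. It relies on anticommutators of cubic operators, as do \cite{CHN23b,Chr23}; the latter traces the idea to Bell.

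\begin{lemma}\label{lem:cubic}
Let $A=\sum f(x_1,x_2,x_3)c_{x_1}^\#c_{x_2}c_{x_3}$, where $f$ has finite support, on which $x_2,x_3$ determine $x_1$. Let $Q_{i,z}$ be the quadratic operator obtained by fixing $x_i=z$ and deleting the $i$-th factor. Then
\[
\{A,A^*\}\le C\sum_{i,z}Q_{i,z}^*Q_{i,z}+CZ,
\]
where $Z=\sum f^2$ if $c^\#=c$, and $Z=\sum f(x_1,x_2,x_3)^2c_{x_1}^*c_{x_1}$ if $c^\#=c^*$.
\end{lemma}

\begin{proof}
Let $F$ be the antisymmetrization of $f$ in the variables that belong to annihilation operators. Put $L_{xy}=\sum_zF_{xyz}c_z$ and $Q_x=\sum_yc_yL_{xy}$. If $c^\#=c$, the CAR give
\[
\{A,A^*\}=9\sum_xQ_x^*Q_x-18\sum_{x,y}L_{xy}^*L_{xy}+6\sum F^2 .
\]
If $c^\#=c^*$, then with $M_y=\sum_xc_x^*L_{xy}$ and $P_{yz}=\sum_xF_{xyz}c_x$ they give
\[
\{A,A^*\}=\sum_xQ_x^*Q_x+4\sum_yM_y^*M_y-4\sum_{x,y}L_{xy}^*L_{xy}+2\sum_{y,z}P_{yz}^*P_{yz}.
\]
Drop the negative terms. Each $Q_z$ and $M_z$ is a linear combination of $Q_{1,z},Q_{2,z},Q_{3,z}$, and each $P_{yz}$ has at most two summands.
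\end{proof}

\begin{proposition}\label{prop:form}
As forms on $\mathcal F_{\le2N}$, we have $\pm W\prec\cT+\kappa$. For each $\epsilon>0$ and large $\kappa$, we also have $K\ge\frac14\cT-C_\epsilon\kappa^{1+\epsilon}$ on this space.
\end{proposition}

\begin{proof}
Let $\ev{\cdot}$ be the expectation in a normalized $\psi\in\mathcal F_{\le2N}$. On this space $\cN\le3N$. Treating $e(p)\le\kappa^2$ by Cauchy--Schwarz and \eqref{eq:shellsum}, and the other momenta by $\cN\le3N$, we get
\begin{equation}\label{eq:N2}
\cN^2\prec\kappa\cT .
\end{equation}
For dyadic $1\le R<\kappa^{20}$ let $W_R$ be the part of $W$ with $R\le|k|<2R$. We claim that
\begin{equation}\label{eq:WR}
|\ev{W_R}|\prec(R^{-1/2}+\kappa^{-1/6})\ev\cT+(\kappa\ev\cT)^{1/2}.
\end{equation}
Sort the monomials of $W_R$ by the highest dyadic shell $\{E\le e<2E\}$ met by their four momenta, by the first factor whose momentum lies in that shell, and by which momenta lie in $\BF$. For each $E$ there are at most $64$ classes. Up to taking the adjoint, each has the form
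\[
W'=\sum_{x\in S_1}\sum_kg_k\one_{S_2}(x+k)\no{a_x^*a_{x+k}\sigma_k},\qquad\sigma_k=\sum_y\one_{S_3}(y)\one_{S_4}(y-k)a_y^*a_{y-k}.
\]
Here $R\le|k|<2R$, each $S_i\subset\{e<2E\}$ lies on one side of the Fermi surface, and $e\ge E$ on $S_1$. Put $\Lambda=\kappa+R$ and let $C_0$ be a large constant.

\emph{The case $E\le C_0\Lambda^2$.} With $A_x=\sum_kg_k\one_{S_2}(x+k)\no{a_{x+k}\sigma_k}$, we have
\begin{equation}\label{eq:Wprime}
|\ev{W'}|\le\sum_{x\in S_1}\|c_x\psi\|\ev{\{A_x,A_x^*\}}^{1/2}\le\ev\cT^{1/2}\Big(E^{-1}\sum_{x\in S_1}\ev{\{A_x,A_x^*\}}\Big)^{1/2}.
\end{equation}
Lemma~\ref{lem:cubic} applies to $A_x$ or to $A_x^*$. By Lemma~\ref{lem:lattice}(a) and \eqref{eq:g}, $|S_i|\prec\Lambda E$ and
\[
\gamma:=\Lambda\sum_{R\le|k|<2R}g_k^2\le\frac C\kappa\Big(\frac1R+\frac1\kappa\Big),\qquad
\tau:=\sup_z\sum_{k:\,e(z+k)<2E}g_k\prec\kappa^{-2/3}E^{1/2}.
\]
We sum each of the terms from Lemma~\ref{lem:cubic} over $x$.

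Deleting the factor with momentum $x+k$ leaves $\pm g_k\sigma_k$ or its adjoint, and this operator contains an annihilation operator. The proof of Lemma~\ref{lem:ops}(a) and \eqref{eq:N2} bound its squared norm on $\psi$ by $\prec g_k^2\kappa\ev\cT$. The total is $\prec E\gamma\kappa\ev\cT$.

Deleting a factor of $\sigma_k$, with momentum $z$, leaves $Q=\pm\sum_km_kc_{\alpha_k}^\#c_{\beta_k}$. Here $\{\alpha_k,\beta_k\}=\{x+k,z\pm k\}$ and $0\le m_k\le g_k$, and $m_k=0$ unless $x,z,\alpha_k,\beta_k$ all lie in $\{e<2E\}$. The CAR and Cauchy--Schwarz give
\[
\|Q\psi\|^2\le\sum_km_k^2\|c_{\beta_k}\psi\|^2+\sum_{k,k'}m_km_{k'}\big(\|c_{\alpha_k}c_{\beta_k}\psi\|^2+\|c_{\alpha_k}c_{\beta_{k'}}\psi\|^2\big).
\]
Summed over $x$ and $z$, the first term is $\prec E\gamma\ev\cN$. The second is at most $2\tau^2\ev{\cN^2}$, because the sums over $k$ and $k'$, at fixed annihilated momenta, each give at most $\tau$.

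The term $Z$ contributes $\prec E\gamma\ev\cN$ if $c^\#=c^*$. If $c^\#=c$, then $\sigma_k$ has at most $|L_k|$ summands, and $Z$ contributes $\prec E\gamma\kappa^2\min\{R,\kappa\}\le CE\kappa$.

Altogether, the last bracket in \eqref{eq:Wprime} is $\prec(R^{-1}+\kappa^{-1/3})\ev\cT+\kappa$. There are $O(\log\kappa)$ such shells, so their contribution obeys \eqref{eq:WR}.

\emph{The case $E>C_0\Lambda^2$.} Now $x,x+k\notin\BF$ and $e(x+k)\ge E/4$, so we may assume $e\ge E/4$ on $S_2$. Also $\no{a_x^*a_{x+k}\sigma_k}=a_x^*\sigma_ka_{x+k}$. With $\psi_i(\xi)=\sum_{x\in S_i}e^{ix\cdot\xi}a_x\psi$ and $\Phi(\xi)=\sum_kg_ke^{-ik\cdot\xi}\sigma_k$, this gives
\[
\ev{W'}=(2\pi)^{-3}\int_{\mathbb T^3}\ev{\psi_1(\xi),\Phi(\xi)\psi_2(\xi)}\di\xi .
\]
The operator $\Phi(\xi)$ is the second quantization, with respect to the $a_p$, of an operator of Hilbert--Schmidt norm at most $C\kappa^{-1}R^{-1/2}E^{3/4}$. On $\mathcal F_{\le2N}$ its norm is at most $\sqrt{2N}$ times this number. Since $\int\|\psi_i\|^2\le C\ev\cT/E$, we get $|\ev{W'}|\le C\kappa^{1/2}R^{-1/2}E^{-1/4}\ev\cT$. Summing over $E$ completes the proof of \eqref{eq:WR}.

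\emph{Conclusion.} The modes not covered by the $W_R$ have $|k|\ge\kappa^{20}$ and form a potential $V_\infty$ with $\|V_\infty\|_2\le C\kappa^{-10}$. Their part $W_\infty$ of $W$ differs from $\kappa^{-1}\sum_{i<j}V_\infty(x_i-x_j)$ by an exchange term bounded by $C\kappa^{-38}\cN$. By Sobolev's inequality, $\pm V_\infty(x_i-x_j)\le C\kappa^{-10}(1-\Delta_{x_i})$. As $\sum_i(1-\Delta_{x_i})\le\cT+C\kappa^5$, we find $\pm W_\infty\le C\kappa^{-3}(\cT+1)$. Together with \eqref{eq:WR}, this proves the first claim.

For the second, use \eqref{eq:WR} only for $R\ge\kappa^{\epsilon/2}$. For smaller $R$, positivity of $\rho_k^*\rho_k$ and Wick's theorem give $\no{\rho_k^*\rho_k}\ge-|L_k|-2\cN$. These modes thus contribute at least $-C\kappa^{1+\epsilon}-C\kappa^{\epsilon/2-1}\cT$. Hence $W\ge-\frac14\cT-C_\epsilon\kappa^{1+\epsilon}$ for large $\kappa$, and we conclude by \eqref{eq:K}.
\end{proof}

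In particular $\ev{\Psi,\cT\Psi}\prec\kappa$, so $|N_*-N|\prec\kappa$. Thus $K\ge0$ in the sectors with $N_*$ and $N_*\pm1$ particles, the only ones in which we use $K$ from now on. Next we show that $\cM$ is concentrated. The argument is an Agmon-type estimate; see \cite{MP23} for a bosonic analogue.

\begin{lemma}\label{lem:moments}
For every fixed $m$ we have $\|\cM^m\Psi\|\prec1$.
\end{lemma}

\begin{proof}
Let $\Psi_t=\one(\cM\ge t)\Psi$ and $y(t)=\ev{\Psi_t,(\cT+\kappa)\Psi_t}$. Since $\cT+\kappa\ge\kappa\cM$, Proposition~\ref{prop:form} gives $\ev{\Psi_t,K\Psi_t}\ge y(t)/8$ for $t\ge C_\epsilon\kappa^\epsilon$. On the other hand, $\ev{\Psi_t,K\Psi}=0$ and $W$ changes $\cM$ by at most $4$. Therefore
\[
\ev{\Psi_t,K\Psi_t}=-\ev{\Psi_t,W(\Psi_{t-4}-\Psi_t)}\le C_\epsilon\kappa^\epsilon\,y(t)^{1/2}\big(y(t-4)-y(t)\big)^{1/2}.
\]
Hence $y(t)\le(1+c_\epsilon\kappa^{-2\epsilon})^{-1}y(t-4)$ for these $t$. As $y(0)\prec\kappa$ and $\|\Psi_t\|^2\le y(t)/\kappa$, the distribution of $\cM$ decays exponentially on the scale $\kappa^{2\epsilon}$. Since $\epsilon$ is arbitrary, the claim follows.
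\end{proof}

We write $\|\zeta\|_*\prec\alpha$ if $\|\cM^m\zeta\|\prec\alpha$ for every fixed $m$. Splitting at $\cM=\kappa^\epsilon$ and using Lemma~\ref{lem:moments} with a large exponent shows that
\begin{equation}\label{eq:cutoff}
\|Y\Psi\|_*\prec\|Y\Psi\|+\kappa^{-10}\qquad\text{if }Y=\OO(\kappa^{10})\text{ or }Y=(\cN+1)^{1/2}.
\end{equation}
By \eqref{eq:pull} and Lemma~\ref{lem:ops},
\begin{equation}\label{eq:first}
\|c_p\Psi\|\prec e(p)^{-1},\qquad\|b_k(f)\Psi\|_*\prec\kappa\|f\|_\infty .
\end{equation}
Our two \emph{bootstrap quantities} are
\[
\Xi=\sup_p\|c_p\Psi\|\le1,\qquad\eta=\|(\cN+1)^{1/2}\Psi\|+\sup_{k\neq0}\|D_k\Psi\|\ge1 .
\]
By \eqref{eq:cutoff}, $\|D_k\Psi\|_*\prec\eta$, and $\|Y\Psi\|_*\prec\alpha\eta$ whenever $Y=\OO_\cN(\alpha)$.

\section{Bosonized Modes}\label{sec:modes}

Fix $k\ne0$, and let $h$ be multiplication by $\lambda_p=\lambda_{k,p}$ on $\ell^2(L_k)$.

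\begin{lemma}[Equation of motion]\label{lem:motion}
We have
\begin{align*}
[b_k(f),K]&=2b_k(hf)+2g_k\ev{1,f}\rho_k+\OO_\cN(\|f\|_2),\\
[b_k^\dagger(f),K]&=-2b_k^\dagger(hf)-2g_k\ev{1,f}\rho_k+\OO_\cN(\|f\|_2).
\end{align*}
\end{lemma}

\begin{proof}
For $p\in L_k$ and $x=p-k$, \eqref{eq:J} and the CAR give
\[
[c_xc_p,K]=(\varepsilon_x+\varepsilon_p)c_xc_p+J_xc_p-J_pc_x+\{c_x,J_p\},\qquad
\{c_x,J_p\}=2g_k\rho_k-2\sum_\ell g_\ell a_{x-\ell}^*a_{p-\ell}.
\]
Multiply by $f_p$ and sum. We have $\varepsilon_x+\varepsilon_p=2\lambda_p+O(1)$, and the terms $J_xc_p$ and $J_pc_x$ give $\OO_\cN(\|f\|_2)$ by Lemmas~\ref{lem:CS}(b) and~\ref{lem:ops}(b). The last sum gives $-2X_k(g*f)$. By Young's inequality,
\[
\|g*f\|_2\le\|g\one_{|\ell|\le\kappa}\|_1\|f\|_2+\|g\one_{|\ell|>\kappa}\|_2\,N^{1/2}\|f\|_2\le C\|f\|_2 ,
\]
so Lemma~\ref{lem:ops}(a) applies. The second identity is the adjoint of the first one for $-k$.
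\end{proof}

To diagonalize the linear part we use the matrices of \cite{CHN23a,CHN24}. Put $v=h^{1/2}1$ and
\[
\omega=\big(h^2+2g_k|v\rangle\langle v|\big)^{1/2},\qquad F=h^{-1/2}\omega^{1/2},\qquad G=h^{1/2}\omega^{-1/2},\qquad u=\omega^{-1/2}v .
\]
Then $F^TG$ is the identity, $Fu=1$ and $u=G^T1$. For $\lambda>0$ let $\varphi_{k,\lambda}=g_k(\omega+\lambda)^{-1}u$.

\begin{lemma}\label{lem:matrices}
\begin{enumerate}
\item[(a)] $h\le\omega\prec h$, $\|G\|\le1$, $\|F\|\prec1$, $\|u\|^2\le|L_k|$ and $\|\omega^{-1}u\|\prec1$.
\item[(b)] The $p$-th entries of $F\varphi_{k,\lambda}$ and $G\varphi_{k,\lambda}$ lie between $\theta_0g_k/(\lambda_p+\lambda)$ and $g_k/(\lambda_p+\lambda)$, where $\theta_0^{-1}=1+2g_k\sum_p\lambda_p^{-1}\prec1$.
\item[(c)] $\|\varphi_{k,\lambda}\|^2=I_k(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $h^2\le\omega^2\le\theta_0^{-1}h^2$. Operator monotonicity of the square root gives the first four claims of (a). The resolvent formula for a rank-one perturbation reads
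\[
(\omega^2+t^2)^{-1}v=\theta(t)(h^2+t^2)^{-1}v,\qquad\theta(t)=\Big(1+2g_k\sum_p\frac{\lambda_p}{\lambda_p^2+t^2}\Big)^{-1}\in[\theta_0,1].
\]
Since $x^{-3}=\frac4\pi\int_0^\infty(x^2+t^2)^{-2}\di t$, it implies $\|\omega^{-1}u\|^2=\ev{v,\omega^{-3}v}\le\ev{v,h^{-3}v}=\sum_p\lambda_p^{-2}\prec1$.

For (b), insert the resolvent formula in $F\varphi_{k,\lambda}=g_kh^{-1/2}(\omega+\lambda)^{-1}v$ and $G\varphi_{k,\lambda}=g_kh^{1/2}\omega^{-1}(\omega+\lambda)^{-1}v$, using
\[
\frac1{x+\lambda}=\frac2\pi\int_0^\infty\frac{t^2\di t}{(t^2+x^2)(t^2+\lambda^2)},\qquad
\frac1{x(x+\lambda)}=\frac2\pi\int_0^\infty\frac{\lambda\di t}{(t^2+x^2)(t^2+\lambda^2)}.
\]
For (c), differentiate the last identity in $\lambda$ and use $2g_k\ev{v,(\omega^2+t^2)^{-1}v}=1-\theta(t)$. This gives
\[
\|\varphi_{k,\lambda}\|^2=g_k^2\ev{v,\omega^{-1}(\omega+\lambda)^{-2}v}=\frac{g_k}\pi\int_0^\infty\frac{t^2-\lambda^2}{(t^2+\lambda^2)^2}\big(\theta(t)-1\big)\di t .
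\]
The term $-1$ integrates to zero.
\end{proof}

Define
\[
A_k(\varphi)=b_k\big(\tfrac{F+G}2\varphi\big)+b_k^\dagger\big(\tfrac{F-G}2\varphi\big),\qquad
A_k^\dagger(\varphi)=b_k\big(\tfrac{F-G}2\varphi\big)+b_k^\dagger\big(\tfrac{F+G}2\varphi\big).
\]
Both are $\OO_\cN(\|\varphi\|)$, and $A_k^\dagger(\varphi)^*=A_{-k}(\varphi(-\,\cdot))$. Since $Fu=1$,
\begin{equation}\label{eq:rho}
\rho_k=A_k(u)+A_k^\dagger(u)+D_k .
\end{equation}

\begin{lemma}[The modes almost annihilate $\Psi$]\label{lem:modes}
We have
\begin{equation}\label{eq:modes}
\|KA_k(\varphi)\Psi+2A_k(\omega\varphi)\Psi\|_*\prec\eta\|\varphi\|,\qquad
\|KA_k^\dagger(\varphi)\Psi-2A_k^\dagger(\omega\varphi)\Psi\|_*\prec\eta\|\varphi\|.
\end{equation}
Moreover, $\|A_k(\varphi)\Psi\|\prec\eta\|\omega^{-1}\varphi\|$, and consequently $\|\rho_k\Psi-A_k^\dagger(u)\Psi\|_*\prec\eta$.
\end{lemma}

\begin{proof}
The identities $hF=G\omega$ and $(h+2g_k|1\rangle\langle1|)G=F\omega$ turn Lemma~\ref{lem:motion} into
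\[
[A_k(\varphi),K]=2A_k(\omega\varphi)+2g_k\ev{1,G\varphi}D_k+\OO_\cN(\|\varphi\|).
\]
Here $g_k|\ev{1,G\varphi}|\le g_k|L_k|^{1/2}\|\varphi\|\le C\|\varphi\|$. This identity and its adjoint give \eqref{eq:modes}.

Next, the vector $e^{-tK}A_k(e^{-2t\omega}\varphi)\Psi$ tends to zero as $t\to\infty$. By \eqref{eq:modes} and $K\ge0$, its derivative has norm $\prec\eta\|e^{-2t\omega}\varphi\|$. If $\varphi$ has spectral support in $E\le\omega<2E$, then $\int_0^\infty\|e^{-2t\omega}\varphi\|\di t\le\|\omega^{-1}\varphi\|$. The spectrum of $\omega$ meets only $O(\log\kappa)$ dyadic intervals, because $\max_p\lambda_p\le C\kappa^2\min_p\lambda_p$. This proves the bound on $A_k(\varphi)\Psi$. The last claim follows from \eqref{eq:rho}, Lemma~\ref{lem:matrices}(a) and \eqref{eq:cutoff}.
\end{proof}

\section{Many-Body Error Estimates}\label{sec:errors}

\subsection{Momenta on the Opposite Side}

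Fix $q$. For $k\in\cO_q$ put $\varphi_k=\varphi_{k,\lambda_k(q)}$ and $Y_k=A_k^\dagger(\varphi_k)$, and let
\[
d_q=\sum_{k\in\cO_q}c_{q_k}^*Y_k .
\]
By Lemma~\ref{lem:matrices}, $\|\varphi_k\|\prec g_k$, so $\|Y_k\Psi\|_*\prec g_k\eta$. Also
\begin{equation}\label{eq:Y}
Y_k=b_k(f_k^-)+b_k^\dagger(f_k^+),\qquad|f_k^\pm(p)|\le\frac{g_k}{\lambda_{k,p}+\lambda_k(q)} .
\end{equation}

\begin{proposition}\label{prop:dress}
We have $\|d_q\Psi\|\prec\eta/\kappa$, and there is a vector $\zeta$ with $\|\zeta\|\prec\eta/\kappa$ such that
\begin{equation}\label{eq:dress}
c_q\Psi=-s_qd_q\Psi+(K+\varepsilon_q)^{-1}\Big(\zeta-2s_q\sum_{k\in\cS_q}g_k\rho_kc_{q_k}\Psi\Big).
\end{equation}
\end{proposition}

\begin{proof}
We first note that
\begin{equation}\label{eq:orth}
\|\zeta_k\|_*\prec g_k\eta\ \text{ for all }k\quad\Longrightarrow\quad\Big\|\sum_kc_{q_k}^*\zeta_k\Big\|\prec\eta/\kappa .
\end{equation}
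Indeed, for low $q_k$ use the triangle inequality and Lemma~\ref{lem:lattice}(d). For high $q_k$ use Lemma~\ref{lem:CS}(a) and \eqref{eq:g}. In particular $\|d_q\Psi\|\prec\eta/\kappa$.

Recall that $\varepsilon_q+\varepsilon_{q_k}=2\lambda_k(q)+O(1)$ and $(\omega+\lambda_k(q))\varphi_k=g_ku$. By \eqref{eq:J} and Lemma~\ref{lem:modes},
\begin{align*}
(K+\varepsilon_q)c_{q_k}^*Y_k\Psi&=J_{q_k}^*Y_k\Psi+c_{q_k}^*(K+\varepsilon_q+\varepsilon_{q_k})Y_k\Psi\\
&=J_{q_k}^*Y_k\Psi+2g_kc_{q_k}^*\rho_k\Psi+c_{q_k}^*\zeta_k,\qquad\|\zeta_k\|_*\prec g_k\eta .
\end{align*}
Multiply by $s_q$, sum over $k\in\cO_q$ and add \eqref{eq:pull}. The terms $g_kc_{q_k}^*\rho_k\Psi$ cancel. By \eqref{eq:orth}, it remains to show that $\|\sum_kJ_{q_k}^*Y_k\Psi\|\prec\eta/\kappa$. (The estimates also show that the series converge, and $K$ is closed.)

For low $q_k$ this follows from $J_{q_k}^*=\OO(1)$ and Lemma~\ref{lem:lattice}(d). For high $q_k$ write
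\[
J_{q_k}^*Y_k=J_{q_k}^*b_k(f_k^-)+b_k^\dagger(f_k^+)J_{q_k}^*+[J_{q_k}^*,b_k^\dagger(f_k^+)],\qquad\|f_k^\pm\|_\infty\le\frac{2g_k}{e(q_k)}\le\frac{2g_k}\kappa .
\]
Apply Lemma~\ref{lem:CS}(b) with $\mathbf x$ the two momenta of the pair, which determine $k$. By \eqref{eq:Gamma}, the sums of the first two terms are $\OO(\kappa^{-1})$. By Lemmas~\ref{lem:ops}(c) and~\ref{lem:lattice}(d), the commutators sum to $\OO(\kappa\sum_{q_k\text{ high}}g_k/e(q_k))=\OO(\kappa^{-1})$.
\end{proof}

\subsection{Momenta on the Same Side}

\begin{lemma}\label{lem:triple}
For $k\neq0$ and $e(p)\le\kappa^8$,
\[
\|(b_k(1)+D_k)c_p\Psi\|\prec\min\{1+\kappa\|c_p\Psi\|,\ \kappa/e(p)\}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:cutoff} and \eqref{eq:first}, $\|c_p\Psi\|_*\prec\|c_p\Psi\|+\kappa^{-10}\prec e(p)^{-1}$. As $D_k=\OO(\kappa)$, both bounds hold for $D_k$. By Proposition~\ref{prop:form} and \eqref{eq:pull},
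\[
\|\cT^{1/2}c_p\Psi\|^2\prec\ev{c_p\Psi,(K+\kappa)c_p\Psi}\prec\|c_p\Psi\|+\kappa\|c_p\Psi\|^2 .
\]
With Lemma~\ref{lem:ops}(a), this gives the first bound for $b_k(1)$.

For the second, let $f_t=e^{-t(2h+\varepsilon_p)}1$. By Lemma~\ref{lem:motion} and \eqref{eq:J},
\[
\frac{\mathrm d}{\mathrm dt}e^{-tK}b_k(f_t)c_p\Psi=e^{-tK}\Big(2g_k\ev{1,f_t}\rho_kc_p+\OO_\cN(\|f_t\|_2)c_p+J_pb_k(f_t)+[b_k(f_t),J_p]\Big)\Psi .
\]
By Lemma~\ref{lem:ops} and \eqref{eq:first}, the norm of the right side is
\[
\prec\big(|k|^{-3/2}\|f_t\|_1+\kappa^{1/2}\|f_t\|_2\big)e(p)^{-1}+\kappa\|f_t\|_\infty .
\]
We have $\int_0^\infty\|f_t\|_1\di t\prec\kappa$ and $\int_0^\infty\|f_t\|_\infty\di t\le2/e(p)$. By Cauchy--Schwarz, $\int_0^\infty\|f_t\|_2\di t\prec\kappa^{1/2}$. Integrating over $t$ proves the claim.
\end{proof}

\begin{lemma}\label{lem:same}
For every $I\subset\cS_q$,
\[
\Big\|\sum_{k\in I}g_k\rho_kc_{q_k}\Psi\Big\|\prec\kappa^{-1}+\sup_{k\in I}\|c_{q_k}\Psi\| .
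\]
\end{lemma}

\begin{proof}
For the part $b_k^\dagger(1)$ of $\rho_k$, use Lemma~\ref{lem:CS}(a) with $r=2$, then \eqref{eq:Gamma} and \eqref{eq:cutoff}. For $b_k(1)+D_k$ use the triangle inequality. If $q_k$ is low, we apply the first bound of Lemma~\ref{lem:triple}, and if $\kappa<e(q_k)\le\kappa^8$, the second. In both cases Lemma~\ref{lem:lattice}(d) gives the claim. Finally, $\|b_k(1)+D_k\|\le2N$ on $\mathcal F_{\le2N}$. By Cauchy--Schwarz, the terms with $e(q_k)>\kappa^8$ thus contribute at most $CN\kappa^{-1}(\kappa^{-8}\ev{\Psi,\cT\Psi})^{1/2}\prec\kappa^{-3/2}$.
\end{proof}

If $e(q)$ and $e(q_k)$ are both of order one, Lemma~\ref{lem:same} gains nothing in the bootstrap. For these terms we use that $\rho_k$ mostly creates excitations of high energy.

\begin{lemma}\label{lem:low}
For all $p,q$ and $k\ne0$ we have $\|(K+\varepsilon_q)^{-1}\rho_kc_p\Psi\|\prec e(p)\eta$.
\end{lemma}

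\begin{proof}
Since $\|[\rho_k,c_p]\|\le1$, Lemma~\ref{lem:modes} gives $\|\rho_kc_p\Psi-c_pA_k^\dagger(u)\Psi\|\prec\eta$. Let $\chi=A_k^\dagger(\frac12\omega^{-1}u)\Psi$, so that $\|\chi\|_*\prec\eta$. By \eqref{eq:J}, $Kc_p\chi=c_pK\chi-(\varepsilon_pc_p+J_p)\chi$, and by \eqref{eq:modes}, $\|K\chi-A_k^\dagger(u)\Psi\|\prec\eta$. Hence $\|\rho_kc_p\Psi-Kc_p\chi\|\prec e(p)\eta$. Now use $0\le K(K+\varepsilon_q)^{-1}\le1$ and $\varepsilon_q\ge\frac14$.
\end{proof}

\section{Analysis of the Leading-Order Term}\label{sec:leading}

By Lemma~\ref{lem:matrices}(c), $\nR(q)=\sum_{k\in\cO_q}\|\varphi_k\|^2$.

\begin{lemma}[Size of the RPA term]\label{lem:size}
We have $0\le\nR(q)\prec(\kappa+e(q))^{-2}$. If $\hat V(k)\ge c|k|^{-2}$ for $k\neq0$ and $e(q)\le\kappa^2$, then also $(\kappa+e(q))^{-2}\prec\nR(q)$.
\end{lemma}

\begin{proof}
The upper bound follows from $\|\varphi_k\|\prec g_k$ and $\|\varphi_k\|^2\le4g_k^2|L_k|e(q)^{-2}$, together with \eqref{eq:g} and \eqref{eq:Gamma}. For the lower bound let $R=C_1(1+e(q)/\kappa)$, with $C_1$ so large that $q$ lies within distance $R/4$ of the Fermi sphere. Then $\cO_q$ contains at least $cR^3$ vectors with $cR\le|k|\le R$. For these, $|L_k|\ge c\kappa^2R$, and all $\lambda_{k,p}$, including $\lambda_k(q)$, are at most $C\kappa R$. By Lemma~\ref{lem:matrices},
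\[
\|\varphi_k\|^2\ge\|G\varphi_k\|^2\ge c\,\theta_0^2\,\kappa^{-2}R^{-4}\cdot\kappa^2R\cdot(\kappa R)^{-2}.
\]
Summing over these $k$ gives $(\kappa R)^{-2}\prec\nR(q)$.
\end{proof}

The hypotheses on $\eta$ and $\Xi$ in the next lemma are verified in Section~\ref{sec:conclusion}.

\begin{lemma}\label{lem:leading}
Suppose that $\eta\prec1$ and $\Xi\prec\kappa^{-1}$. Then, for $e(q)\le\kappa^2$,
\[
\big|\|d_q\Psi\|^2-\nR(q)\big|\prec\kappa^{-2}e(q)^{-1}.
\]
\end{lemma}

\begin{proof}
All sums over $k,k'$ run over $\cO_q$. By the CAR,
\begin{equation}\label{eq:dnorm}
\|d_q\Psi\|^2=\sum_k\|Y_k\Psi\|^2-\sum_{k,k'}\ev{c_{q_{k'}}Y_k\Psi,c_{q_k}Y_{k'}\Psi}.
\end{equation}

\emph{The first sum.} We have $\|Y_k\Psi\|^2=\|Y_k^*\Psi\|^2+\ev{\Psi,[Y_k^*,Y_k]\Psi}$. By Lemma~\ref{lem:modes}, $\|Y_k^*\Psi\|\prec\|\omega^{-1}\varphi_k\|\prec g_k/e(q)$. Next, $Y_k=X_k(f)$ for a function $f$ with $\|f\|_2\prec g_k$, and
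\[
[X_k(f)^*,X_k(f)]=\sum_pf_p^2(a_p^*a_p-a_{p-k}^*a_{p-k}).
\]
The expectation of this commutator is $\|f_k^+\|^2-\|f_k^-\|^2+O(\Xi^2\|f\|_2^2)$, and $\|f_k^+\|^2-\|f_k^-\|^2=\ev{F\varphi_k,G\varphi_k}=\|\varphi_k\|^2$. So the first sum in \eqref{eq:dnorm} equals $\nR(q)$ up to an error $\prec\kappa^{-2}e(q)^{-2}+\kappa^{-4}$.

\emph{The second sum.} Put
\[
\alpha_k=\frac{g_k}{\lambda_k(q)},\qquad\beta_k^2=g_k^2\sum_{p\in L_k}\frac{1+\kappa/\lambda_{k,p}}{(\lambda_{k,p}+\lambda_k(q))^2},\qquad m_k=\frac1{\kappa+e(q_k)}.
\]
By \eqref{eq:Y}, $\|[c_x,Y_k]\|\le\alpha_k$ for all $x$. Also $Y_k=\OO(\beta_k)$: apply Lemma~\ref{lem:CS}(b) with $r=1$ to the momentum of larger energy in each pair, for which $w^{-1}\le1+\kappa/\lambda_{k,p}$. By Lemma~\ref{lem:lattice}(b),
\[
\beta_k\prec g_k(1+\kappa/e(q))^{1/2},\qquad\beta_k\prec\kappa^{3/2}\alpha_k .
\]
Together these give $\beta_k\prec\kappa^{3/2}g_km_k$. By hypothesis, \eqref{eq:first} and \eqref{eq:cutoff}, we have $\|c_{q_{k'}}\Psi\|_*\prec m_{k'}+\kappa^{-10}$. Therefore $\|c_{q_{k'}}Y_k\Psi\|\prec\alpha_k+\beta_km_{k'}$, and the modulus of the second sum in \eqref{eq:dnorm} is
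\[
\prec\Big(\sum_k\alpha_k\Big)^2+2\Big(\sum_k\alpha_km_k\Big)\Big(\sum_k\beta_k\Big)+\Big(\sum_k\beta_km_k\Big)^2 .
\]
Lemma~\ref{lem:lattice}(d) yields
\begin{align*}
\sum_k\alpha_k&\prec\kappa^{-1}e(q)^{-1}+\kappa^{-2},&\sum_k\alpha_km_k&\prec\kappa^{-2}e(q)^{-1},\\
\sum_k\beta_k&\prec\kappa^{-1/2},&\sum_k\beta_km_k&\prec\kappa^{-2}(1+\kappa/e(q))^{1/2}.
\end{align*}
For $e(q)\le\kappa^2$, all the resulting errors are $\prec\kappa^{-2}e(q)^{-1}$.
\end{proof}

\section{Conclusion of the Proof of Proposition~\ref{prop:main}}\label{sec:conclusion}

Proposition~\ref{prop:dress} and Lemma~\ref{lem:same} imply
\begin{equation}\label{eq:basic}
\|c_q\Psi+s_qd_q\Psi\|\prec\frac{\eta/\kappa+\Xi}{e(q)},\qquad\|c_q\Psi\|\prec\frac\eta\kappa+\frac\Xi{e(q)} .
\end{equation}

\paragraph{Bounding $\Xi$ by $\eta$.}
Fix $0<\theta<1$ and split the sum in \eqref{eq:dress} at $e(q_k)=\kappa^\theta$. By Lemmas~\ref{lem:low} and~\ref{lem:lattice}(d), the terms with $e(q_k)\le\kappa^\theta$ contribute $\prec\kappa^{\theta-1}\eta$ to $\|c_q\Psi\|$. By Lemma~\ref{lem:same} and the second bound in \eqref{eq:basic}, the others contribute $\prec\eta/\kappa+\kappa^{-\theta}\Xi$. Taking the supremum over $q$, we obtain
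\[
\Xi\prec\kappa^{\theta-1}\eta+\kappa^{-\theta}\Xi .
\]
For large $\kappa$ the last term can be absorbed on the left. Since $\theta$ is arbitrary,
\begin{equation}\label{eq:boot1}
\Xi\prec\eta/\kappa .
\end{equation}

\paragraph{Bounding $\eta$ by $\Xi$.}
By \eqref{eq:first}, $\|c_p\Psi\|^2\prec\Xi/e(p)$. So \eqref{eq:shellsum} and Lemma~\ref{lem:moments} give
\[
\ev{\Psi,\cN\Psi}\le\sum_{p\text{ low}}\|c_p\Psi\|^2+\ev{\Psi,\cM\Psi}\prec\kappa\Xi+1 .
\]
The part $D_k'$ of $D_k$ with both momenta high satisfies $\|D_k'\Psi\|\le\|\cM\Psi\|\prec1$. The remainder is a sum of terms $\pm c_x^*c_{x'}$ with $x'=x+s_xk$, in which $x$ or $x'$ is low. By Lemma~\ref{lem:CS}(a), \eqref{eq:cutoff} and Lemma~\ref{lem:lattice}(c),
\[
\|(D_k-D_k')\Psi\|^2\prec\sum_x\frac1{w_x}\Big(\frac\Xi{e(x')}+\kappa^{-20}\Big)\le\Big(\frac\Xi\kappa+\kappa^{-20}\Big)\sum_x\frac1{w_xw_{x'}}\prec\kappa\Xi+1 .
\]
Hence $\eta^2\prec1+\kappa\Xi$. With \eqref{eq:boot1} this gives $\eta^2\prec\eta$, that is,
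\[
\eta\prec1,\qquad\Xi\prec\kappa^{-1}.
\]

\paragraph{The asymptotic formula.}
The last bound and \eqref{eq:first} give $\|c_q\Psi\|^2\prec(\kappa+e(q))^{-2}$, which is \eqref{eq:size}. For $e(q)>\kappa^2$, both $\|c_q\Psi\|^2$ and $\nR(q)$ are $\prec e(q)^{-2}$, so \eqref{eq:main} holds in this range. For $e(q)\le\kappa^2$, \eqref{eq:basic} and Proposition~\ref{prop:dress} give
\[
\big|\|c_q\Psi\|^2-\|d_q\Psi\|^2\big|\le\|c_q\Psi+s_qd_q\Psi\|\,\big(\|c_q\Psi\|+\|d_q\Psi\|\big)\prec\kappa^{-2}e(q)^{-1}.
\]
Together with Lemma~\ref{lem:leading}, this proves \eqref{eq:main}. \qed

\end{document}
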